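\documentclass[oneside,a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
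\newcommand{\one}{\mathbf{1}}
\newcommand{\lact}{\triangleright}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\ihom}[1]{\lfloor #1\rfloor}
\newcommand{\Ind}{\mathbf{Ind}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\core}{core}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title{Clifford theory for module categories in the infinite setting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that whenever a finite tensor category acts on an abelian category, the action preserves finite length, and every simple object generates an exact module subcategory. No finiteness is assumed of the category acted upon. This follows from a structure theorem for actions of finitary rigid monoidal categories, which rests on a pigeonhole principle for spaces of morphisms. As a first application, we extend Clifford's theorem from finite groups to all finite-dimensional Hopf algebras: if a Hopf algebra $K$ of dimension $n$ acts on an arbitrary algebra $A$, then every simple $A\#K$-module has length at most $n$ over $A$. We also establish lying over and incomparability for the prime ideals of $A$. As a second application, we prove that the tensor product of an arbitrary simple module over a semisimple Lie algebra with a finite-dimensional module has an essential socle of finite length.
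\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Actions of monoidal categories organize a large part of representation theory. A Hopf algebra acting on a ring gives an action on the modules over that ring, and projective functors act on the modules over a semisimple Lie algebra. In both examples the monoidal category is small, while the category on which it acts can be very large.

The structure theory of module categories is best developed when both are small. Its central notion is due to Etingof and Ostrik~\cite{EO}: a module category is \emph{exact} if $Q\lact M$ is projective for every object $M$ and every projective $Q$. The following theorem, which they had conjectured, shows how readily exactness arises in the finite case.

\begin{introthm}[{\cite[Theorem~7.1]{CSZ}}]\label{thm:known}
Let $\cC$ be a finite tensor category and let $A$ be a simple algebra object in $\cC$. Then the $\cC$-module category of $A$-modules in $\cC$ is exact.
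\end{introthm}

This theorem, like its counterparts in $2$-representation theory~\cite{MM,KMMZ}, relies on three properties of the module category:
\begin{enumerate}
\item its objects have finite length, and only finitely many are simple;
\item its morphism spaces are finite-dimensional;
\item it has enough projectives.
\end{enumerate}
They are needed because the proof counts indecomposable summands and applies the Perron--Frobenius theorem to the resulting numbers. The reconstruction theorems of Stroi\'nski and Zorman~\cite{SZ} do without the first two properties, but take as input an object that is \emph{internally} a projective generator. For other recent work on exactness beyond the finite setting, see~\cite{CS,SY}.

Our purpose is to drop all three assumptions. It turns out that every simple object is internally a projective generator of the module subcategory it generates, and that this subcategory is always small. For a simple object $L$, write $\gen{L}$ for the full subcategory of subquotients of the objects $X\lact L$, where $X\in\cC$.

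\begin{introthm}\label{thm:tensor}
Let $\cC$ be a finite tensor category with projective generator $Q$. Let $\cM$ be any abelian $\cC$-module category whose action is exact in both variables.
\begin{enumerate}
\item If $L\in\cM$ is simple, then every object of $\gen{L}$ has finite length. There are finitely many simple objects in $\gen{L}$ up to isomorphism. Each of them generates $\gen{L}$, and is both a subobject and a quotient of $Q\lact L$.
\item The module category $\gen{L}$ is exact: the functor $Q\lact-$ sends its short exact sequences to split ones, and $Q\lact M$ is projective and injective in $\gen{L}$ for all $M\in\gen{L}$.
\item For $X\in\cC$, the functor $X\lact-$ preserves noetherian objects and artinian objects of $\cM$.
\end{enumerate}
\end{introthm}

In particular, Theorem~\ref{thm:known} extends to simple ind-algebras that have a minimal right ideal, see Corollary~\ref{cor:wedderburn}.

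We deduce Theorem~\ref{thm:tensor} from a result about \emph{finitary rigid} categories, that is, rigid monoidal categories with finite-dimensional morphism spaces and finitely many indecomposable objects. A non-zero object of such a category may act by zero on a non-zero object of $\cM$. In Section~\ref{sec:apex} we attach to a simple object $L$ an object $P\in\cC$, which takes over the role of $Q$. We call $M\in\gen{L}$ \emph{null} if $P\lact M=0$.

\begin{introthm}\label{thm:main}
Let $\cC$ be a finitary rigid category, $\cM$ any abelian $\cC$-module category, and $L\in\cM$ a simple object.
\begin{enumerate}
\item Every object of $\gen{L}$ has a finite filtration each of whose factors is simple or null.
\item Up to isomorphism, $\gen{L}$ contains finitely many simple objects that are not null. Each of them generates $\gen{L}$, is a subobject of some $X\lact L$, and is a quotient of some $Y\lact L$.
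\item The functor $P\lact-$ sends every short exact sequence in $\gen{L}$ to a split one.
\item For $X\in\cC$, the object $X\lact L$ has an essential socle of finite length, and its endomorphism ring is right artinian.
\end{enumerate}
\end{introthm}

The proof has three steps.
\begin{enumerate}
\item A dimension count on finite-dimensional spaces of morphisms shows that $\End(X\lact L)$ is artinian. It also bounds the length of chains $L_1,L_2,\dots$ of pairwise non-isomorphic simple objects in which each term is a quotient of a translate of the previous one. This count is the new ingredient.
\item With artinian endomorphism rings available, the Perron--Frobenius argument of~\cite{MM,KMMZ,CSZ} shows that $P\lact-$ splits all morphisms between translates of $L$.
\item For a simple object at the end of a maximal chain, this splitting forces the asserted filtrations. It then follows that all other members of the chain behave in the same way.
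\end{enumerate}

Our first application is to Hopf algebras. Clifford's theorem says that a simple module over a skew group ring of a finite group has finite length over the coefficient ring. The theorem below is its analogue for all finite-dimensional Hopf algebras. Neither semisimplicity of $K$ nor any finiteness of $A$ is assumed.

\begin{introthm}\label{thm:clifford}
Let $K$ be a Hopf algebra of dimension $n$, and let $A$ be any left $K$-module algebra.
\begin{enumerate}
\item Every simple left $A\#K$-module has length at most $n$ over $A$.
\item For every simple left $A$-module $L$, the induced module $(A\#K)\otimes_A L$ has length at most $n$ over $A\#K$.
\item A left $A\#K$-module is noetherian (artinian) if and only if it is so over $A$.
\end{enumerate}
\end{introthm}

One consequence is that the bound of Bergen, Cohen, and Fischman~\cite{BCF} for irreducible actions holds without their assumption of finite Goldie rank, see Corollary~\ref{cor:hopf}.

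Since Theorem~\ref{thm:tensor} asks nothing of $\cM$, we may also apply it to localizations of bimodule categories. This gives control over prime ideals. The \emph{core} of an ideal of $A$ is the largest $K$-stable ideal it contains. A non-zero module algebra is \emph{$K$-prime} if products of non-zero $K$-stable ideals are non-zero.

\begin{introthm}\label{thm:primes}
Let $K$ be a Hopf algebra of dimension $n$, and let $A$ be a $K$-prime left $K$-module algebra.
\begin{enumerate}
\item The algebra $A$ has at most $n$ minimal prime ideals, and their intersection $N$ satisfies $N^n=0$.
\item A prime ideal of $A$ is minimal if and only if its core is zero.
\end{enumerate}
\end{introthm}

These are the relations of lying over and incomparability. For group actions and group gradings they go back to Lorenz and Passman~\cite{LP} and to Cohen and Montgomery~\cite{CoMo}. Montgomery and Schneider~\cite{MS} formulated them for Hopf algebras and proved them for several classes, leaving the general case open. Under chain conditions on $A$, closely related results are due to Skryabin and Van~Oystaeyen~\cite{SvO}.

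Our second application uses the full strength of Theorem~\ref{thm:main}.

\begin{introthm}\label{thm:lie}
Let $\fg$ be a complex semisimple Lie algebra, $L$ any simple $\fg$-module, and $V$ a finite-dimensional $\fg$-module. Then $V\otimes L$ has an essential socle of finite length. Moreover, a simple module is a submodule of some such $V\otimes L$ if and only if it is a quotient of one.
\end{introthm}

The assertion about the socle was proved in type $A$ by Chen, Coulembier, and Mazorchuk~\cite{CCM}. Mackaay, Mazorchuk, and Miemietz~\cite{MMM} proved it for holonomic $L$ and conjectured it in general. By an example of Stafford~\cite{St}, the module $V\otimes L$ itself can have infinite length. Hence null factors cannot be omitted from Theorem~\ref{thm:main}, and Theorem~\ref{thm:tensor} fails for infinite tensor categories. We are not aware of earlier proofs of Theorems~\ref{thm:tensor}--\ref{thm:lie} in this generality.

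The rest of the article is arranged as follows. Section~\ref{sec:prelim} fixes conventions. Section~\ref{sec:pigeon} contains the dimension count and its two consequences. In Section~\ref{sec:apex} we construct $P$ and prove the splitting property. Theorems~\ref{thm:tensor} and~\ref{thm:main} are proved in Section~\ref{sec:structure}, Theorems~\ref{thm:clifford} and~\ref{thm:primes} in Section~\ref{sec:hopf}, and Theorem~\ref{thm:lie} in Section~\ref{sec:lie}.

\section{Preliminaries}\label{sec:prelim}

Categories and functors are linear over a field $\Bbbk$, which is arbitrary except in Section~\ref{sec:lie}. After enlarging the universe, we may treat any given category as small. We refer to~\cite{EGNO} for monoidal and module categories, and to~\cite{Mo} for Hopf algebras.

\subsection{Finitary rigid categories}

\begin{definition}
A \emph{finitary rigid category} is an additive, idempotent complete monoidal category $\cC$ such that
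\begin{enumerate}
\item the morphism spaces of $\cC$ are finite-dimensional;
\item $\cC$ has finitely many indecomposable objects up to isomorphism;
\item every object of $\cC$ has a left and a right dual.
\end{enumerate}
\end{definition}

The unit $\one$ need not be indecomposable. Until Subsection~\ref{ssec:tensor}, we fix such a category $\cC$ and an abelian $\cC$-module category $\cM$. Let $\Theta$ be the direct sum of a set of representatives of the indecomposable objects of $\cC$. Thus $\cC=\add(\Theta)$, where $\add$ denotes closure under finite direct sums and direct summands.

We abbreviate $X\otimes Y$ to $XY$ and $X\lact M$ to $XM$, do likewise for morphisms, and suppress associators. The duals of $X$ are labelled so that
\begin{equation}\label{eq:adj}
\cM(XM,N)\cong\cM(M,X^\vee N),\qquad \cM({}^\vee\! XM,N)\cong\cM(M,XN).
\end{equation}
Morphisms that correspond under these bijections are called \emph{mates}. The functor $X\lact-$ has adjoints on both sides, so it is exact and cocontinuous.

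The following relation was studied for Lie algebra modules in~\cite{MMM}.

\begin{definition}
For simple objects $L,L'\in\cM$, write $L\preceq L'$ if $L'$ is a quotient of $XL$ for some $X\in\cC$.
\end{definition}

This is a preorder. We have $L\preceq L'$ if and only if $\cM(\Theta L,L')\neq0$. By~\eqref{eq:adj}, this holds if and only if $L$ embeds in $YL'$ for some $Y\in\cC$.

\subsection{Ind-completions}\label{ssec:ind}

The category $\Ind(\cM)$ is a Grothendieck category, and the action of $\cC$ extends to it. The embedding $\cM\to\Ind(\cM)$ is exact and fully faithful. It preserves simple objects, since every subobject in $\Ind(\cM)$ of an object of $\cM$ is a directed union of subobjects lying in $\cM$.

In a Grothendieck category, simple objects are finitely generated, and every non-zero finitely generated object has a simple quotient. The functor $X\lact-$ preserves finitely generated objects, because its right adjoint preserves directed unions. Hence every non-zero quotient of $XL$, for $L$ simple, has a simple quotient.

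\subsection{Split morphisms}

A morphism $f$ is \emph{split} if $fsf=f$ for some morphism $s$. Direct sums and direct summands of split morphisms are split. In an abelian category, the kernel and the image of a split morphism are direct summands of its source and target, respectively.

Suppose that $B\in\cM$ has a right artinian endomorphism ring. Then $\add(B)$ is a Krull--Schmidt category whose radical is nilpotent. Every morphism in $\add(B)$ decomposes as
\begin{equation}\label{eq:decomp}
f\cong f^{+}\oplus f^{0},
\end{equation}
where $f^+$ is an isomorphism and $f^0$ lies in the radical. The source of $f^+$ is unique up to isomorphism, since it is the image of $f$ in the semisimple quotient of $\add(B)$.

\section{A pigeonhole principle for module categories}\label{sec:pigeon}

\subsection{Products of frames}

For $M,N\in\cM$, put $[M,N]=\cM(\Theta M,N)$. This is a right module over the finite-dimensional algebra $\Gamma=\End_\cC(\Theta)$.

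\begin{definition}
A \emph{frame} in $[M,N]$ is a finite-dimensional $\Gamma$-submodule. For frames $U\subseteq[M',M]$ and $V\subseteq[M'',M']$, define
\begin{align*}
U\circ V&=\spn\{u\circ\Theta v \mid u\in U,\ v\in V\}\subseteq\cM(\Theta\Theta M'',M),\\
U*V&=\spn\{\varphi\circ fM'' \mid \varphi\in U\circ V,\ f\in\cC(\Theta,\Theta\Theta)\}\subseteq[M'',M].
\end{align*}
\end{definition}

Then $U*V$ is again a frame. Put $h=\dim\cC(\Theta,\Theta\Theta)$. Since $\Theta\Theta\in\add(\Theta)$, we may fix morphisms $\iota_i\colon\Theta\to\Theta\Theta$ and $p_i\colon\Theta\Theta\to\Theta$, for $1\le i\le r$, such that
\begin{equation}\label{eq:idem}
\sum_{i=1}^r\iota_i\circ p_i=\mathrm{id}_{\Theta\Theta}.
\end{equation}
The numbers $r$ and $h$ depend only on $\cC$.

The product $*$ is associative. Indeed, by~\eqref{eq:idem} the space $\cC(\Theta,\Theta\Theta\Theta)$ is spanned by the morphisms $f\Theta\circ f'$, and also by the morphisms $\Theta f\circ f'$, where $f,f'\in\cC(\Theta,\Theta\Theta)$. So both bracketings of $U*V*W$ equal the span of all $u\circ\Theta v\circ\Theta\Theta w\circ g$ with $g\in\cC(\Theta,\Theta\Theta\Theta)$.

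If $M'$ is simple and $U,V$ are non-zero, then
\begin{equation}\label{eq:nonzero}
U*V\ne0.
\end{equation}
To see this, note that a non-zero $v\in V$ is an epimorphism, and hence so is $\Theta v$. Thus $u\circ\Theta v\ne0$ for $u\neq0$. By~\eqref{eq:idem}, its composite with some $\iota_iM''$ is non-zero.

\begin{lemma}\label{lem:pigeon}
Let $M_0,\dots,M_{m+1}\in\cM$, and let $V_j\subseteq[M_j,M_{j-1}]$ be frames, for $1\le j\le m+1$. Put $U_j=V_1*\dots*V_j\subseteq[M_j,M_0]$. Let $N_j\subseteq\Theta^\vee M_0$ be the sum of the images of the mates $\hat u\colon M_j\to\Theta^\vee M_0$ of the elements $u\in U_j$.

If $U_{m+1}\neq0$ and the sum $N_1+\dots+N_m$ is direct, then $m\le rh$.
\end{lemma}

\begin{proof}
Write $M=M_{m+1}$ and $W=U_{m+1}$. Consider
\[
E=\{\varphi\in\cM(\Theta\Theta M,M_0)\mid \varphi\circ\iota_iM\in W\text{ for all }i\}.
\]
By~\eqref{eq:idem}, an element of $E$ is determined by these $r$ composites. Hence $\dim E\le r\dim W$.

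For $1\le j\le m$, put $T_j=V_{j+1}*\dots*V_{m+1}$ and $E_j=U_j\circ T_j$. Associativity gives $U_j*T_j=W$, so $E_j\subseteq E$. Moreover, $W$ is the sum of the spaces $E_j\circ fM$, where $f$ runs through a basis of $\cC(\Theta,\Theta\Theta)$. Hence $\dim W\le h\dim E_j$.

The mate of $u\circ\Theta t$, for $u\in U_j$ and $t\in T_j$, is $\hat u\circ t\colon\Theta M\to\Theta^\vee M_0$. It factors through $N_j$. Since the $N_j$ are independent, the sum $E_1+\dots+E_m$ is direct. Therefore
\[
\frac{m}{h}\dim W\le\sum_{j=1}^m\dim E_j\le\dim E\le r\dim W. \qedhere
\]
\end{proof}

\subsection{The case of simple objects}

\begin{proposition}\label{prop:chains}
If $L_m\preceq\dots\preceq L_2\preceq L_1$ are pairwise non-isomorphic simple objects of $\cM$, then $m\le rh$.
\end{proposition}

\begin{proof}
Put $M_0=L_1$, $M_{m+1}=L_m$, and $M_j=L_j$ for $1\le j\le m$. Every $[M_j,M_{j-1}]$ is non-zero, so it contains a non-zero frame $V_j$. By~\eqref{eq:nonzero} we have $U_{m+1}\ne0$. Each $N_j$ is a finite direct sum of copies of $L_j$, so the $N_j$ are independent. Now apply Lemma~\ref{lem:pigeon}.
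\end{proof}

\begin{proposition}\label{prop:artin}
If $L\in\cM$ is simple, then $\End(XL)$ is right artinian for every $X\in\cC$.
\end{proposition}

\begin{proof}
Let $D$ be the division ring $\End(L)$. It acts on the right of $\cM(XL,N)$ by $u\cdot d=u\circ Xd$, and this action corresponds to precomposition under~\eqref{eq:adj}. We claim that $[L,L]$ is finite-dimensional over $D$.

Suppose otherwise. We construct non-zero frames $V_1,V_2,\ldots\subseteq[L,L]$ such that the $D$-spans $U_jD$ of the products $U_j=V_1*\dots*V_j$ are independent. Let $V_1$ be any non-zero frame, and assume that $V_1,\dots,V_{j-1}$ have been chosen. Choose a $D$-linear map $\pi\colon[L,L]\to D^s$, with $s$ finite, that is injective on $U_1D+\dots+U_{j-1}D$. Consider the conditions
\[
\pi(u\circ\Theta y\circ fL)=0\qquad\text{for all }u\in U_{j-1}\text{ and }f\in\cC(\Theta,\Theta\Theta)
\]
on an element $y\in[L,L]$. They are $D$-linear in $y$, because $\Theta\Theta d\circ fL=fL\circ\Theta d$. It suffices to impose them for $u$ and $f$ in bases over $\Bbbk$, so there are finitely many. Hence they have a solution $y\ne0$. Put $V_j=y\Gamma$. Then $U_j=U_{j-1}*V_j$ lies in $\ker\pi$, and so does $U_jD$. This completes the construction.

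Finitely many $D$-independent morphisms out of $L$ combine to a monomorphism from a power of $L$. So the subobjects $N_j\subseteq\Theta^\vee L$ of Lemma~\ref{lem:pigeon} are independent. By~\eqref{eq:nonzero}, every $U_j$ is non-zero. The lemma now gives a contradiction for $m=rh+1$, which proves the claim.

It follows that $\End(XL)\cong\cM({}^\vee\! XXL,L)$ is finite-dimensional as a right vector space over $D$. Its right ideals are $D$-subspaces, so it is right artinian.
\end{proof}

\section{The apex of a simple object}\label{sec:apex}

Fix a simple object $L\in\cM$, and put $\cB=\add(\Theta L)$. This category contains every $XL$ and is stable under the action. By Proposition~\ref{prop:artin}, it is Krull--Schmidt with nilpotent radical. The category $\gen{L}$ consists of the subquotients of objects of $\cB$.

\subsection{Inert objects and null objects}

Call $X\in\cC$ \emph{inert} if $X\Theta L=0$. An inert object annihilates all of $\gen{L}$. If $X$ is inert, then so is $YXZ$ for all $Y,Z\in\cC$. The unit is not inert.

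The next definition adapts the apex of Chan and Mazorchuk~\cite{ChMa} to our situation.

\begin{definition}
The \emph{apex} $\cJ$ of $L$ is the set of isomorphism classes of non-inert indecomposable objects that are direct summands of $\Theta X\Theta$ for every non-inert $X$. We put $P=\bigoplus_{F\in\cJ}F$.
\end{definition}

\begin{lemma}\label{lem:apex}
The set $\cJ$ is non-empty, and the following hold.
\begin{enumerate}
\item For $X,Y\in\cC$, the object $XPY$ is the direct sum of an object of $\add(P)$ and an inert object.
\item We have $P^\vee\cong P$.
\item If $X$ is not inert, then every $F\in\cJ$ is a direct summand of $PXP$. In particular, every $F\in\cJ$ is a direct summand of $PP$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that if $X$ and $Y$ are not inert, then neither is $X\Theta Y$. Put $Z=Y\Theta$. As $ZL\neq0$, the unit $L\to Z^\vee ZL$ is non-zero, and hence monic. So $X\Theta Z^\vee Y\Theta L$ contains $X\Theta L\neq0$. Since $\Theta Z^\vee\in\add(\Theta)$, the claim follows.

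Let $F_1,\dots,F_s$ be the non-inert indecomposable objects. By the claim, $F_1\Theta F_2\Theta\cdots\Theta F_s$ has a non-inert indecomposable summand. This summand lies in $\add(\Theta F_i\Theta)$ for every $i$, so it belongs to $\cJ$.

Statement (1) is immediate from the definition. For (2), let $F\in\cJ$. The triangle identities exhibit $F$ as a summand of $FF^\vee F$, and $F^\vee$ as a summand of $F^\vee FF^\vee$. So $F^\vee$ is not inert, and it lies in $\cJ$ by (1). Thus duality permutes the finite set $\cJ$.

For (3), the object $P\Theta X\Theta P$ is not inert by the claim. By (1), neither is $PXP$. Hence $F$ is a summand of $\Theta PXP\Theta$. Applying (1) again, we see that it is a summand of $PXP$.
\end{proof}

Recall that $M\in\gen{L}$ is \emph{null} if $PM=0$. Subquotients of null objects are null. By Lemma~\ref{lem:apex}(1), if $M$ is null, then so is every $XM$.

\begin{lemma}\label{lem:null}
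No non-zero subobject or quotient of an object of $\cB$ is null. For every $M\in\gen{L}$, the counit $PP^\vee M\to M$ has null cokernel.
\end{lemma}

\begin{proof}
The object $L$ is not null, since otherwise $\Theta L$ would be null and $P$ would be inert. If $0\neq N\subseteq XL$, then $L$ is a quotient of ${}^\vee\! XN$. If $N\ne0$ is a quotient of $XL$, then $L$ embeds in $X^\vee N$. In neither case can $N$ be null. Finally, $P^\vee\cong P$ sends the counit to a split epimorphism, and so annihilates its cokernel.
\end{proof}

\subsection{Splitting of morphisms}

The following argument is a version of the Perron--Frobenius count in~\cite{MM,KMMZ}, on which~\cite{CSZ} also builds. The element $e$ below is modelled on the idempotent of Kildetoft and Mazorchuk~\cite{KM}. We phrase the count in terms of morphisms, as we have no projective objects at our disposal.

\begin{proposition}\label{prop:split}
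For every morphism $f$ in $\cB$, the morphism $Pf$ is split.
\end{proposition}

\begin{proof}
Let $G$ be the split Grothendieck algebra of $\cC$ over $\mathbb{R}$, modulo the span of the inert objects. The span of $\cJ$ is an ideal of $G$. By Lemma~\ref{lem:apex}(3), the operator $x\mapsto[P]x[P]$ on this ideal has a matrix with strictly positive entries. By the Perron--Frobenius theorem it has an eigenvector $e=\sum_{F\in\cJ}e_F[F]$ with all $e_F>0$, and the corresponding eigenspace is a line. Both $[P]e$ and $e[P]$ lie in that eigenspace, so $[P]e=\lambda e$ and $e[P]=\lambda'e$ for some $\lambda,\lambda'$. Computing $e[P]e$ in two ways and using $e^2\ne0$, we find that
\begin{equation}\label{eq:eigen}
[P]e=e[P]=\lambda e.
\end{equation}

For $B\in\cB$, let $\nu(B)$ be the number of indecomposable summands of $B$, and put $w(B)=\sum_Fe_F\,\nu(FB)$. The function $w$ is additive on direct sums. It is positive on non-zero objects by Lemma~\ref{lem:null}, and $w(PB)=\lambda w(B)$ by~\eqref{eq:eigen}.

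For a morphism $g$ in $\cB$, let $\rho(g)$ be the value of $w$ on the source of $g^+$, in the notation of~\eqref{eq:decomp}. Then $\rho$ is additive on direct sums, it vanishes exactly on the radical, and
\[
\rho(Pg)=\lambda\rho(g)+\rho(Pg^0).
\]
The assignment $X\mapsto\rho(Xf)$ defines a linear form on $G$. So~\eqref{eq:eigen} gives
\[
\sum_{F\in\cJ}e_F\,\rho(PFf)=\lambda\sum_{F\in\cJ}e_F\,\rho(Ff).
\]
Comparing the last two displays, we find that $P(Ff)^0$ is radical for every $F\in\cJ$.

Let $\mathcal{R}$ be the class of morphisms $g$ in $\cB$ such that $Xg$ is radical for all $X\in\cC$. It is an ideal of $\cB$ that is stable under the action. By Lemma~\ref{lem:apex}(1), it contains each $P(Ff)^0$.

We claim that $\mathcal{R}=0$. Otherwise $\mathcal{R}$ contains a non-zero morphism $XL\to YL$, and hence also its mate $s\colon L\to TL$, where $T=X^\vee Y$. As $L$ is simple, $s$ is monic. Then every composite
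\[
L\xrightarrow{\;s\;}TL\xrightarrow{\;Ts\;}TTL\longrightarrow\cdots\longrightarrow T^{\otimes j}L
\]
is monic. But it is a product of $j$ radical morphisms, so it vanishes for large $j$. This contradiction proves the claim.

Thus $P(Ff)^0=0$. So the image of $(Ff)^0$ is null, and it is zero by Lemma~\ref{lem:null}. Therefore $Ff$ is the direct sum of an isomorphism and a zero morphism. Summing over $F\in\cJ$ shows that $Pf$ is split.
\end{proof}

\section{The module category generated by a simple object}\label{sec:structure}

\subsection{The general case}

We keep the notation of Section~\ref{sec:apex}, and define
\[
\cS=\{M\in\gen{L}\mid PM\in\cB\},\qquad \mu(M)=\nu(PM)\quad\text{for }M\in\cS.
\]
The full subcategory $\cS$ contains $\cB$ and all null objects. We have $\mu(M)=0$ exactly when $M$ is null.

\begin{lemma}\label{lem:S}
For every morphism $g$ in $\cS$, the morphism $Pg$ is split. Consequently, $\cS$ is closed under kernels, images and cokernels, and $\mu$ is additive on short exact sequences in $\cS$.
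\end{lemma}

\begin{proof}
The morphism $Pg$ lies in $\cB$, so $PPg$ is split by Proposition~\ref{prop:split}. By Lemma~\ref{lem:apex}(3), $Pg$ is a direct summand of $PPg$, so it is split as well. Hence $P$ sends the kernel, image and cokernel of $g$ to direct summands of objects of $\cB$.
\end{proof}

Call $L$ \emph{maximal} if $L\preceq L'$ implies $L'\preceq L$, for all simple objects $L'$.

\begin{lemma}\label{lem:step}
Assume that $\cM$ is a Grothendieck category and that $L$ is maximal. Let $M\in\cS$ be non-null, and let $M_1\subseteq M$ be the image of the counit $PP^\vee M\to M$. Then $M/M_1$ is null, and there is a morphism from $M_1$ to an object of $\cB$ whose image is simple. If $M_2$ denotes its kernel, then $M_1$, $M_2$ and $M_1/M_2$ lie in $\cS$, and $\mu(M_2)<\mu(M)$.
\end{lemma}

\begin{proof}
The quotient $M/M_1$ is null by Lemma~\ref{lem:null}, so $M_1\neq0$. The source $PP^\vee M\cong PPM$ of the counit lies in $\cB$. Hence $M_1\in\cS$, and $M_1$ has a simple quotient $L'$ by Subsection~\ref{ssec:ind}. As $L'$ is a quotient of an object of $\cB$, we have $L\preceq L'$. By maximality, $L'$ embeds in some $YL$. The composite $M_1\to L'\to YL$ is the required morphism. Its kernel and image lie in $\cS$ by Lemma~\ref{lem:S}, and $\mu(L')>0$ by Lemma~\ref{lem:null}.
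\end{proof}

\begin{lemma}\label{lem:all}
Under the assumptions of Lemma~\ref{lem:step}, we have $\cS=\gen{L}$.
\end{lemma}

\begin{proof}
Since $\cS$ contains $\cB$ and is closed under cokernels, it suffices to show that every subobject $N$ of an object $M\in\cS$ lies in $\cS$. We use induction on $\mu(M)$. If $M$ is null, then so is $N$.

Otherwise, take $M_2\subseteq M_1\subseteq M$ as in Lemma~\ref{lem:step}, and put $N_i=N\cap M_i$. The quotient $N/N_1$ is null, so $PN\cong PN_1$. It is thus enough to show that $N_1\in\cS$. By induction $N_2\in\cS$, so we may assume that $N_1\neq N_2$. Then $N_1/N_2\cong M_1/M_2$ lies in $\cS$, as does $M_1/N_2$. Hence so do the cokernel $M_1/N_1$ of $N_1/N_2\to M_1/N_2$, and the kernel $N_1$ of $M_1\to M_1/N_1$.
\end{proof}

\begin{proposition}\label{prop:symmetric}
If $\cM$ is a Grothendieck category, then every simple object of $\cM$ is maximal. In other words, $\preceq$ is an equivalence relation.
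\end{proposition}

\begin{proof}
Let $L_0$ be simple. By Proposition~\ref{prop:chains}, there is a maximal $L$ with $L_0\preceq L$. Then $L_0$ embeds in some $YL$. So $L_0$ is a non-null object of $\gen{L}$, and it lies in $\cS$ by Lemma~\ref{lem:all}. By Lemma~\ref{lem:null}, the counit $PP^\vee L_0\to L_0$ is non-zero, and its source lies in $\cB$. Hence $L\preceq L_0$. Being equivalent to a maximal object, $L_0$ is maximal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We work in $\Ind(\cM)$. There $L$ is maximal by Proposition~\ref{prop:symmetric}, so Lemmas~\ref{lem:step} and~\ref{lem:all} apply. If $M$ lies in $\cM$, then so do the subobjects $M_1$ and $M_2$ of Lemma~\ref{lem:step}, since they are an image and a kernel of morphisms in $\cM$.

Statement (1) follows from Lemma~\ref{lem:step} by induction on $\mu$. Statement (3) follows from Lemma~\ref{lem:S}.

For (2), let $L'\in\gen{L}$ be simple and non-null. The counit exhibits $L'$ as a quotient of an object of $\cB$, so $L\preceq L'$. By maximality $L'\preceq L$. Thus $L'$ is a subobject of some $XL$, and $\gen{L'}=\gen{L}$. Any finite family of pairwise non-isomorphic such $L'$ gives an epimorphism from $\Theta L$ onto their direct sum. So there are at most $\mu(\Theta L)$ of them.

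For (4), let $N$ be a non-zero subobject of $XL$. Choose a non-zero subobject $M\subseteq N$ with $\mu(M)$ minimal. By Lemma~\ref{lem:null}, $M$ is not null. Minimality forces $M_2=0$ in Lemma~\ref{lem:step}, so $M_1\subseteq N$ is simple. No simple subobject of $XL$ is null, so every semisimple subobject of $XL$ has length at most $\mu(XL)$. The statement on endomorphisms is Proposition~\ref{prop:artin}.
\end{proof}

\subsection{The case of finite tensor categories}\label{ssec:tensor}

Now let $\cC$, $Q$ and $\cM$ be as in Theorem~\ref{thm:tensor}. Recall from~\cite[Sections~4.2 and~6.1]{EGNO} that the projective objects of $\cC$ form a tensor ideal, are closed under duals, and coincide with the injective objects. Hence $\cC_0=\add(\one\oplus Q)$ is a finitary rigid category.

\begin{proof}[Proof of Theorem~\ref{thm:tensor}(1) and (2)]
We apply Theorem~\ref{thm:main} to $\cC_0$. Every object of $\cC$ is both a subobject and a quotient of a projective one. So $\gen{L}$ is the same for $\cC_0$ as for $\cC$.

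For $0\neq F\in\cC$, the morphism $\one\to F^\vee F$ is monic. Hence $FM=0$ implies $M=0$. Thus no non-zero object of $\cC_0$ is inert, and no non-zero object of $\gen{L}$ is null. Every projective $F'$ is a direct summand of $F'F^\vee F$, because $F'$ is injective. It follows that $\cJ$ consists of the indecomposable projective objects, so $\add(P)=\add(Q)$.

Statement (1) now follows from Theorem~\ref{thm:main}(1) and~(2). By Theorem~\ref{thm:main}(3), every projective object of $\cC$ splits the short exact sequences of $\gen{L}$. Therefore the functors $\cM(QM,-)\cong\cM(M,Q^\vee-)$ and $\cM(-,QM)\cong\cM({}^\vee Q-,M)$ are exact on $\gen{L}$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tensor}(3)]
By passing to opposite categories, it suffices to treat noetherian objects. Let $\cT$ consist of those $M\in\cM$ for which $QM$ is noetherian. This is a Serre subcategory, it is stable under the action, and its objects are noetherian. We must show that it contains all noetherian objects.

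Suppose that $M\notin\cT$ is noetherian. Replacing $M$ by a quotient, we may assume that all proper quotients of $M$ lie in $\cT$. Then $M$ is simple in the $\cC$-module category $\cM/\cT$, and $M$ has no non-zero subobject in $\cT$. By~\eqref{eq:adj}, neither has any $XM$.

Let $N_1\subseteq N_2\subseteq\cdots$ be a chain of subobjects of $Z=QM$. By (1), the object $Z$ has finite length in $\cM/\cT$. So we may assume that $N_i/N_1\in\cT$ for all $i$. By (2), there is an endomorphism of $QZ$ in $\cM/\cT$ whose kernel is $QN_1$. Since $QZ$ has no non-zero subobject in $\cT$, this endomorphism is represented by a morphism $\varphi\colon Z'\to QZ$ in $\cM$, where $Z'\subseteq QZ$ and $QZ/Z'\in\cT$.

The object $\varphi(QN_i\cap Z')$ lies in $\cT$, so it is zero. Thus the chain $(QN_i\cap Z')_i$ lies between $QN_1\cap Z'$ and $\ker\varphi$. The quotient of these two objects is in $\cT$, so this chain stabilizes. The images of the $QN_i$ in $QZ/Z'$ stabilize as well. Hence so do the $QN_i$, and so do the $N_i$, as $Q\lact-$ is exact and faithful. We conclude that $QM$ is noetherian, which contradicts $M\notin\cT$.
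\end{proof}

In the terminology of~\cite[Section~4]{SZ}, Theorem~\ref{thm:tensor} says that $L$ is a $\cC$-projective $\cC$-generator of $\gen{L}$. The reconstruction theory developed there therefore applies to every simple object.

\begin{corollary}
Let $L\in\cM$ be simple. Then the $\cC$-module category $\gen{L}$ is equivalent to the category of finitely generated modules over the algebra $\ihom{L,L}$ in $\Ind(\cC)$.
\end{corollary}

\begin{proof}
Let $\ihom{L,-}\colon\Ind(\gen{L})\to\Ind(\cC)$ be the right adjoint of $-\lact L$. We have $\Hom(Q,\ihom{L,-})\cong\Hom(QL,-)$, and $QL$ is a compact projective generator. So $\ihom{L,-}$ is exact, faithful and cocontinuous. By~\cite[Theorem~5.1]{SZ}, $\Ind(\gen{L})$ is the Eilenberg--Moore category of the lax module monad $\ihom{L,-\lact L}$. This monad is cocontinuous and $\cC$ is rigid, so it is isomorphic to $-\otimes\ihom{L,L}$. Now restrict to finitely generated objects.
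\end{proof}

\begin{corollary}\label{cor:wedderburn}
Let $A$ be a simple algebra in $\Ind(\cC)$ that has a minimal right ideal. Then the finitely generated right $A$-modules have finite length and form an exact $\cC$-module category.
\end{corollary}

\begin{proof}
Let $L$ be a minimal right ideal. The image of $A\otimes L\to A$ is a non-zero two-sided ideal, so it equals $A$. It is the directed union of the images of $X\otimes L$, where $X\in\cC$ runs through the subobjects of $A$ of finite length. One of these right ideals contains the unit. So $A\in\gen{L}$, and $\gen{L}$ is the category of finitely generated $A$-modules. Now apply Theorem~\ref{thm:tensor}.
\end{proof}

\section{Actions of finite-dimensional Hopf algebras}\label{sec:hopf}

Let $K$ be a Hopf algebra of dimension $n$, let $A$ be a left $K$-module algebra, and put $H=K^*$. Then $A$ is a right $H$-comodule algebra, with coaction $a\mapsto a_{(0)}\otimes a_{(1)}$. Left $A\#K$-modules are the same as \emph{Hopf modules}, that is, left $A$-modules with a compatible right $H$-coaction. We write $S$ for the antipodes, which are bijective.

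\subsection{Simple modules}

For a left $A$-module $M$ and a finite-dimensional left $H$-module $V$, the space $M\otimes V$ is an $A$-module via $a(m\otimes v)=a_{(0)}m\otimes a_{(1)}v$. This is an action of the finite tensor category of $H$-modules, exact in both variables, with projective generator $H$. It is a right action, so we apply Theorem~\ref{thm:tensor} to the reversed category. We need three standard facts.
\begin{enumerate}
\item[(a)] The $H$-module $V\otimes H$ is free of rank $\dim V$.
\item[(b)] If $M$ is a Hopf module, then $m\otimes v\mapsto m_{(0)}\otimes m_{(1)}v$ is an isomorphism of $A$-modules $M^{\oplus\dim V}\cong M\otimes V$.
\item[(c)] The functor $N\mapsto N\otimes H$, with the coaction on the second factor, is right adjoint to the forgetful functor from Hopf modules to $A$-modules.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:clifford}]
Let $L$ be a simple $A$-module. By Theorem~\ref{thm:tensor}, the function $d(N)=\len_A(N\otimes H)$ is finite on $\gen{L}$. It is additive, and $d(N\otimes V)=\dim V\cdot d(N)$ by (a). Again by Theorem~\ref{thm:tensor}, every simple object of $\gen{L}$ is a quotient of $N\otimes H$ whenever $0\ne N\in\gen{L}$. Together with (b), this gives:
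\begin{equation}\label{eq:generator}
\text{every non-zero Hopf module in $\gen{L}$ maps onto every simple object of $\gen{L}$.}
\end{equation}

(1) A simple Hopf module $M$ is finitely generated over $A$, so it has a simple quotient $L$ as an $A$-module. By (c), it embeds in $L\otimes H$. Hence $M\in\gen{L}$. Let $L'$ be any composition factor of $M$ over $A$. By~\eqref{eq:generator} and (c), $M$ embeds in $L'\otimes H$, so $d(L')\ge d(M)/n$. Since $d$ is additive, there are at most $n$ composition factors.

(2) In $A\#K$ we have $ak=k_{(2)}\bigl(S^{-1}(k_{(1)})\cdot a\bigr)$. So, as an $A$-module, $(A\#K)\otimes_AL$ is isomorphic to $L\otimes V$, where $V=K$ carries the $H$-action $x\cdot k=\langle x,S^{-1}(k_{(1)})\rangle k_{(2)}$. The value of $d$ on this module is $n\,d(L)$. By~\eqref{eq:generator}, the value of $d$ on each non-zero Hopf subquotient is at least $d(L)$. So the length over $A\#K$ is at most $n$.

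(3) One implication is trivial. For the other, note that the finite tensor category of right $H$-comodules acts on Hopf modules: $M\otimes V$ carries the diagonal coaction, and $A$ acts on the first factor. For $V=H$, the map in (b) identifies this Hopf module with the Hopf module $M\otimes H$ of (c). If $M$ is a noetherian (artinian) Hopf module, then so is $M\otimes H$, by Theorem~\ref{thm:tensor}(3). Finally, $N\mapsto N\otimes H$ embeds the lattice of $A$-submodules of $M$ into the lattice of Hopf submodules of $M\otimes H$.
\end{proof}

\begin{corollary}\label{cor:hopf}
Let $J(-)$ denote the Jacobson radical.
\begin{enumerate}
\item We have $J(A)^n\subseteq J(A\#K)$ and $J(A\#K)^n\subseteq(A\#K)J(A)$.
\item If the $K$-stable left ideals of $A$ satisfy the ascending (descending) chain condition, then $A$ is left noetherian (artinian).
\item If $A$ is a simple left $A\#K$-module, then $A$ has dimension at most $n$ as a right vector space over the division ring $A^K$.
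\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:clifford}, the ideal $J(A)^n$ annihilates all simple $A\#K$-modules, and $J(A\#K)^n$ annihilates all modules induced from simple $A$-modules. As $A\#K$ is a free right $A$-module, (1) follows. Statement (2) is Theorem~\ref{thm:clifford}(3) for the module $A$.

In (3), the endomorphisms of the $A\#K$-module $A$ are the right multiplications by elements of $A^K$. Given $m$ elements of $A$ that are independent over $A^K$, the density theorem provides an epimorphism $A\#K\to A^{\oplus m}$. As a left $A$-module, $A\#K\cong A^{\oplus n}$, and $A$ has finite length by Theorem~\ref{thm:clifford}(1). Hence $m\le n$.
\end{proof}

\subsection{Prime ideals}

Assume now that $A$ is $K$-prime. The core of an ideal $I$ is the preimage of $I\otimes H$ under the coaction. In particular, cores commute with directed unions.

The finite tensor category of finite-dimensional $H$-bimodules acts on $A$-bimodules by
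\[
a(m\otimes y)b=a_{(0)}mb_{(0)}\otimes a_{(1)}yb_{(1)}\qquad\text{on }M\otimes Y.
\]
We call $M\otimes Y$ a \emph{left twist} of $M$ if $H$ acts on the right of $Y$ through the counit, and define \emph{right twists} symmetrically.

Every left twist of $A$ is isomorphic to a right twist. Indeed, for a left $H$-module $V$, let $V^S$ be the right module with $v\cdot x=S(x)v$. Then $a\otimes v\mapsto a_{(0)}\otimes a_{(1)}v$ is an isomorphism of bimodules $A\otimes V^S\to A\otimes V$. Let $Q=H\otimes H$ be the free $H$-bimodule. Tensoring with $Q$ is a left twist followed by a right twist, so
\begin{equation}\label{eq:twist}
A\otimes Q\text{ is isomorphic to a right twist of }A.
\end{equation}

Call a bimodule $M$ \emph{torsion} if $M\fa=0$ for some non-zero $K$-stable ideal $\fa$. Since $A$ is $K$-prime, the torsion bimodules form a Serre subcategory, and it is stable under the action. Let $\cM$ be the quotient category.

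Call $M$ \emph{torsion-free} if it has no non-zero torsion sub-bimodule. By adjunction, if $M$ is torsion-free, then so is $M\otimes Y$. If $\fq$ is a prime ideal with zero core, then $A/\fq$ is torsion-free.

We say that an ideal $I$ \emph{kills} $M$ if $IM$ is torsion. Torsion is defined in terms of the right action, so this depends only on the isomorphism class of $M$ in $\cM$. The property passes to subquotients. If $I$ kills a subobject of $M$ and $I'$ kills the quotient, then $II'$ kills $M$. For torsion-free $M$, the ideal $I$ kills $M$ exactly when $IM=0$.

\begin{proof}[Proof of Theorem~\ref{thm:primes}]
By Zorn's lemma, every ideal with zero core lies in an ideal $\fp$ that is maximal with this property. Such a $\fp$ is prime. Indeed, the product of two strictly larger ideals contains the product of their cores, which is a non-zero $K$-stable ideal. Moreover, every proper quotient of $A/\fp$ is torsion. So $A/\fp$ is simple in $\cM$.

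Fix one such $\fp$, and put $L=A/\fp$. The coaction gives an injective bimodule map $A\to L\otimes H$, where $H$ is the regular $H$-bimodule. Hence $A\in\gen{L}$.

By Theorem~\ref{thm:tensor}, every simple object $L'$ of $\gen{L}$ is represented by a sub-bimodule of $L\otimes Q$, which is torsion-free. Let $\fq(L')$ be the left annihilator of this representative. It is the largest ideal that kills $L'$. It is prime: if an ideal $I$ does not kill $L'$, then $IL'=L'$ in $\cM$. It also has zero core: a $K$-stable ideal that kills $L'$ kills $L'\otimes Q$, hence kills $L$, and so lies in $\fp$.

(1) For $M\in\gen{L}$, let $d(M)$ be the length in $\cM$ of the left twist of $M$ by the regular left $H$-module. Choose a simple $L'\in\gen{L}$ with $d(L')$ minimal, and let $Z$ be its left twist by that module. By (a) we have $d(Z)=n\,d(L')$. So $Z$ has $m\le n$ composition factors $L_1,\dots,L_m$, which we list from the bottom up. The product $\fq(L_1)\cdots\fq(L_m)$ kills $Z$. But $Z$ is torsion-free, and its left annihilator is $\core(\fq(L'))=0$. Hence
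\[
\fq(L_1)\cdots\fq(L_m)=0.
\]
So every minimal prime is one of the $\fq(L_i)$. Thus there are at most $n$ minimal primes, they have zero core, and $N^n=0$.

(2) Let $\fq$ be a prime ideal with zero core. We show that $\fq$ is maximal among the ideals with zero core. Applied to a minimal prime contained in $\fq$, this shows that $\fq$ is minimal.

The bimodule $A/\fq$ is a non-zero object of $\gen{L}$. So it has a sub-bimodule $L'$ that is simple in $\cM$. Since $\fq$ is prime, $\fq(L')=\fq$. By Theorem~\ref{thm:tensor}, $L'$ is a quotient of $L\otimes Q$, and hence of $A\otimes Q$. By~\eqref{eq:twist} and adjunction, there is a non-zero morphism in $\cM$ from $A$ to a right twist of $L'$.

The image of this morphism has the form $A/\fb$. The ideal $\fb$ has zero core, since $A/\fb$ is not torsion. Choose $\fp'\supseteq\fb$ maximal among the ideals with zero core. Then the simple object $L''=A/\fp'$ is a subquotient of a right twist of $L'$.

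Now apply Theorem~\ref{thm:tensor}(1) to the action of right $H$-modules alone. It shows that, conversely, $L'$ is a subquotient of a right twist of $L''$. An ideal that kills a bimodule also kills its right twists. So $L'$ and $L''$ are killed by the same ideals, which means that $\fq=\fp'$.
\end{proof}

\begin{remark}
Let $A$ be an arbitrary $K$-module algebra. Applying Theorem~\ref{thm:primes} to its $K$-prime quotients shows that taking cores is a surjection from the prime ideals of $A$ onto the $K$-prime ideals. Each fibre consists of at most $n$ pairwise incomparable primes. In particular, if $A$ is $K$-simple, then all its prime ideals are maximal. In that case $A$ is, modulo a nilpotent ideal, a product of at most $n$ simple algebras.
\end{remark}

\section{Simple modules over semisimple Lie algebras}\label{sec:lie}

Let $\fg$ be a complex semisimple Lie algebra, with enveloping algebra $U$ and centre $Z\subseteq U$. For a finite set $\Omega$ of central characters, let $\cM_\Omega$ be the category of $\fg$-modules annihilated by a power of $\bigcap_{\chi\in\Omega}\ker\chi$. A \emph{projective endofunctor} of $\cM_\Omega$ is a direct summand of a functor $\mathrm{pr}_\Omega(V\otimes-)$. Here $V$ is finite-dimensional, and $\mathrm{pr}_\Omega$ is the projection to $\cM_\Omega$. We use the following classical facts.
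\begin{enumerate}
\item[(i)] A simple $\fg$-module has a central character. If a module is annihilated by an ideal of finite codimension in $Z$, then so is its tensor product with $V$, see~\cite{BG}.
\item[(ii)] Projective endofunctors of $\cM_\Omega$ are closed under composition and under taking left and right adjoints. Each is a finite direct sum of indecomposable ones, of which there are finitely many up to isomorphism, see~\cite[Section~3]{BG}.
\item[(iii)] If $\fm\subseteq Z$ is an ideal of finite codimension, then $U/\fm U$ has finite multiplicities under the adjoint action, see~\cite{Ko}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:lie}]
By (i), we may choose $\Omega$ such that $\cM_\Omega$ contains $L$ and $V\otimes L$. Let $\theta$ be the direct sum of the indecomposable projective endofunctors of $\cM_\Omega$. Let $\cM$ be the category of subquotients of finite direct sums of copies of $\theta(L)$. It is abelian, closed under submodules, and stable under projective endofunctors. All its objects are annihilated by a single ideal $\fm\subseteq Z$ of finite codimension.

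Consider the monoidal category formed by the restrictions to $\cM$ of projective endofunctors and of natural transformations between them. Let $\cC$ be its idempotent completion. By (ii), $\cC$ is rigid and equals $\add(\theta)$.

The morphism spaces of $\cC$ are finite-dimensional. Indeed, on $U/\fm U$-modules a natural transformation of projective functors is determined by its value on $U/\fm U$. This value is a bimodule homomorphism between direct summands of bimodules $W\otimes U/\fm U$ and $W'\otimes U/\fm U$, with $W$ and $W'$ finite-dimensional. The space
\[
\Hom_{U\text{-}U}(W\otimes U/\fm U,\;W'\otimes U/\fm U)\cong\Hom_\fg\bigl(W,\;W'\otimes(U/\fm U)^{\mathrm{ad}}\bigr)
\]
is finite-dimensional by (iii).

Thus $\cC$ is a finitary rigid category acting on $\cM$, and $V\otimes L$ has the form $X\lact L$ with $X\in\cC$. By Theorem~\ref{thm:main}(4), it has an essential socle of finite length. By Lemma~\ref{lem:null}, no simple submodule or quotient of $V\otimes L$ is null. Every module $Y\lact L$ with $Y\in\cC$ is a direct summand of some $W\otimes L$. So the last assertion follows from Theorem~\ref{thm:main}(2).
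\end{proof}

\end{document}
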